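\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\Crys}{\mathrm{Crys}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\MIC}{\mathrm{MIC}}
\newcommand{\CW}{\mathrm{CW}}
\newcommand{\Ph}{\mathrm{Ph}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
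\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\et}{\mathrm{\acute et}}

\begin{document}

\title{Prismatic crystals for smooth schemes in characteristic $p$\\
with contact Frobenius lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(A,(p))$ be a crystalline prism and let $X_1$ be smooth over $A/p^2$, with
reduction $X_0$. Wang identified prismatic crystals on $X_0$ with $p$-connections
when the Frobenius of $X_0$ lifts to $X_1$. We obtain such an identification,
compatible with cohomology, from a strictly weaker structure, which we call a
contact Frobenius lifting. It is a solution of an explicit equation on the formal
cotangent bundle of $X_0$. For $p\geq5$ this hypothesis is also necessary, and
contact Frobenius liftings are in bijection with the equivalences. They exist for
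Grassmannians and for the quintic del Pezzo surface, and they do not exist for
projective curves of genus at least two.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a crystalline prism $(A,(p))$ with Frobenius $\phi_A$, and write
$A_n=A/p^{n+1}$ and $A_\infty=A$. Let $X_1$ be a smooth separated $A_1$-scheme of
relative dimension $d$. Let $X_0$ be its reduction, with absolute Frobenius $\Fr$ and
tangent sheaf $\cT$ over $A_0$. For $0\leq n\leq\infty$ we compare two stacks of
exact categories on $X_{0,\et}$. The first, $\Crys_n$, consists of the crystals in
vector bundles over $\cO_\Prism/p^{n+1}$ on the relative prismatic site of
\cite{BS22}. The second, $\Conn_n$, consists of vector bundles modulo $p^{n+1}$ with
a topologically quasi-nilpotent flat $p$-connection. It depends on $X_1$ alone, and
it is the usual category on $X_n$ whenever $X_1$ lifts to some $X_{n+1}$ over
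$A_{n+1}$ (see \S\ref{ssec:conn}).

Wang's theorem \cite[Thm.~1.1]{Wan24} identifies the two stacks, together with their
cohomology, if $\Fr$ lifts to $X_1$. Our aim is to find the exact condition for such
an identification.

\begin{dfn}\label{dfn:simpson}
A \emph{Simpson correspondence} for $X_1$ is a system of $A$-linear equivalences of
stacks of exact categories $\Phi_n:\Conn_n\to\Crys_n$, for $0\leq n<\infty$, equipped
with isomorphisms making it commute with reduction and with compatible isomorphisms
$\Phi_n(\cO)\cong\cO$. We require that $\Phi_0$ induce the identity on
$\mathcal End(\cO)=\cO_{X_0}$. Passing to the limit gives an equivalence $\Phi_\infty$.
\end{dfn}

Let $\pi:Z\to X_0$ be the completion of the cotangent bundle along the zero section,
and let $I\subset\cO_Z$ be the ideal of that section. In coordinates $(x,\xi)$ the
Liouville form is $\eta=\sum\xi_i\,dx_i$. A local lifting $F$ of $\Fr$ to $X_1$, over
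$\phi_A$, gives a one-form
\[\zeta_F=\sum_i\xi_i^p\,\frac{dF^*(x_i)}{p}\]
on $Z$, independent of the coordinates. The other local liftings are the $F+ph$, with
$h=\sum h_i\xi_i^p$ a section of $\Fr^*\cT\subset\Sym^p\cT\subset I$, and
$\zeta_{F+ph}=\zeta_F+dh$.

We also use the group $\CW(Z)\supset I$ of \emph{covectors}, with a map
$D:\CW(Z)\to\Omega^1_Z$ extending $d$ (see \S\ref{ssec:cov}). If $A=W(k)$ for a perfect
field $k$, a covector is a sequence $(f_0,f_1,\dots)$ in $I$, and $D$ sends it to
$\sum_jf_j^{p^j-1}df_j$.

\begin{dfn}\label{dfn:contact}
A \emph{contact Frobenius lifting} of $X_1$ is a pair $(\alpha,S)$. Here $\alpha$ is an
$A_0$-automorphism of $Z$ which is the identity on the zero section, and $S$ assigns a
covector $S_F$ to each local lifting $F$ of $\Fr$, compatibly with \'etale
localization. They are subject to
\begin{equation}\label{eq:contact}
S_{F+ph}=S_F+h,\qquad \alpha^*\eta=\eta-\zeta_F+DS_F .
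\end{equation}
The pair is \emph{plain} if every $S_F$ lies in $I$.
\end{dfn}

For each $F$ there is a unique automorphism $\alpha_F$ of $Z$ over $X_0$ with
$\alpha_F^*\eta=\eta-\zeta_F$. So a global lifting $F$ gives a plain contact Frobenius
lifting, with $\alpha=\alpha_F$ and $S_F=0$. In general $\alpha$ need not commute
with $\pi$.

\begin{thm}[Main theorem]\label{thm:main}
Let $(A,(p))$ and $X_1$ be as above.
\begin{enumerate}
\item[(1)] A contact Frobenius lifting $(\alpha,S)$ of $X_1$, assumed plain if $p\leq3$,
determines a Simpson correspondence $\Phi$. It preserves ranks.
\item[(2)] Let $0\leq n\leq\infty$, and let a smooth lifting $X_{n+1}$ of $X_1$ be given
(a formal lifting if $n=\infty$). Let $\nu$ be the projection from the prismatic topos
to the \'etale topos. For $\Phi$ as in (1) and $M\in\Conn_n(X_0)$ there is an
$A_n$-linear quasi-isomorphism, functorial in $M$,
\[\mathrm R\nu_*\Phi_n(M)\simeq\DR(M,\nabla).\]
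\item[(3)] If $p\geq5$, then $(\alpha,S)\mapsto\Phi$ is a bijection from the contact
Frobenius liftings of $X_1$ to the isomorphism classes of Simpson correspondences. In
particular, a Simpson correspondence exists if and only if a contact Frobenius lifting
exists.
\end{enumerate}
\end{thm}

For a global Frobenius lifting, $\Phi$ is Wang's tensor equivalence. Compatibility with
tensor products has to be given up otherwise, because it forces Frobenius to lift
(Proposition \ref{prop:tensor}). For $p\geq5$ one can always keep compatibility with
duals (Proposition \ref{prop:dual}), and necessity in (3) already follows from the
equivalence for $n=\infty$ (Remark \ref{rmk:infty}). The criterion can be checked in
both directions.

\begin{cor}\label{cor:main}
Let $k$ be an algebraically closed field of characteristic $p$ and let $A=W(k)$.
\begin{enumerate}
\item[(1)] For every $p$, the standard liftings of all Grassmannians and of the quintic
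del Pezzo surface admit Simpson correspondences. Apart from projective spaces, none of
these varieties lifts modulo $p^2$ with its Frobenius.
\item[(2)] Let $p\geq5$. Suppose that $X_0$ is a curve or an abelian variety, or that
$H^0(X_0,\Sym^p\cT/\Fr^*\cT)=0$. Then $X_1$ admits a Simpson correspondence if and only
if $\Fr$ lifts to $X_1$. In particular, no lifting of a projective curve of genus at
least two admits one.
\end{enumerate}
\end{cor}

Items (1) and (3) of Theorem \ref{thm:main} are proved in \S\ref{ssec:proof1}, and item
(2) in \S\ref{ssec:proof2}. The plan is as follows. The two stacks are locally
equivalent, so we must find all local autoequivalences of $\Conn$. We test them on formal
families of rank one objects, which are classified by covectors. An autoequivalence is
determined by its value on a single family (Lemma \ref{lem:rigid}), and each possible
value is realized by an algebraic Fourier integral operator. The key point is that, with
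$p$ as Planck constant, the stationary phase approximation is exact up to an integral
unit (Proposition \ref{prop:key}). It follows that for $p\geq5$ the autoequivalences over
$A$ are precisely the contact transformations of $Z$, which are objects in characteristic
$p$ (Proposition \ref{prop:quant}). A change of Frobenius lifting acts by an explicit
contact transformation, and gluing leads to \eqref{eq:contact}.

\begin{rmk}[Earlier work]
\begin{enumerate}
\item[(1)] For a Frobenius lifting over $A$ the equivalence is due to Ogus \cite{Ogu22},
and to Tian \cite{Tia23} in the affine case with $n=0$. Its crystalline counterparts are
the local Cartier transform of Ogus--Vologodsky \cite{OV07} and its lifting by Shiho
\cite{Shi15}; see also \cite{Ter26}. Wang \cite{Wan24} needs the Frobenius lifting only
modulo $p^2$. Yu \cite{Yu24} treats Koszul-regular subschemes of a smooth scheme with
such a lifting, using $p$-connections on a prismatic envelope.
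\item[(2)] Without a Frobenius lifting, Xu \cite{Xu19} lifts the Cartier transform modulo
$p^n$ for modules carrying an additional stratification. Bhatt \cite{Bha26} reports on
work with Heuer, Petrov and Vologodsky which, over a class of prisms $(A,I)$, identifies
prismatic crystals with $I$-connections up to a twist by a gerbe. Theorem \ref{thm:main}
concerns the full, untwisted categories.
\item[(3)] Generating functions and stationary phase are borrowed from the theory of
Fourier integral operators \cite{Hor71}. The principle that Morita autoequivalences of
differential operators correspond to symplectomorphisms is due to Belov-Kanel and
Kontsevich \cite{BK05}; see also Dodd \cite{Dod15}, and \cite{BKTV22} for canonical
quantization in characteristic $p$. The automorphism $\alpha_F$ appears in \cite{OV07}.
Our treatment of covectors follows Fontaine \cite{Fon77} and Katz \cite{Kat81}.
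\end{enumerate}
\end{rmk}

\begin{rmk}
Two questions are not settled here. For $p\leq3$ we classify only those Simpson
correspondences which preserve $p$-torsion rank one families (Remark \ref{rmk:small}).
We also do not determine when an equivalence exists for one finite $n$ in isolation.
\end{rmk}

\subsection*{Organization}
Definitions and the known local theorem are collected in \S\ref{sec:notation}. The
stationary phase formula occupies \S\ref{sec:key}. Local autoequivalences are classified
in \S\ref{sec:local}, and Theorem \ref{thm:main} is proved in \S\ref{sec:global}. In
\S\ref{sec:remarks} we study when contact Frobenius liftings exist and deduce Corollary
\ref{cor:main}.

\section{Conventions and notation}\label{sec:notation}

Differentials are continuous and relative to $A$. We use multi-index notation, and
$x\cdot\xi=\sum x_i\xi_i$.

An affine $U=\Spec R_0$ \'etale over $X_0$ is \emph{small} if it admits an \'etale map to
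$\mathbb G_m^d$. Let $U_1\to X_1$ be its lifting. A \emph{frame} $(R,x,\phi)$ on $U$
consists of a $p$-completely smooth $A$-algebra $R$ lifting $\cO(U_1)$, invertible
\'etale coordinates $x_1,\dots,x_d\in R$, and a Frobenius lifting $\phi$ of $R$ over
$\phi_A$. Every Frobenius lifting on $U_1$ comes from a frame, and a frame extends
uniquely to each affine \'etale $U'\to U$. Put $R_n=R/p^{n+1}$.

\subsection{$p$-connections}\label{ssec:conn}

Let $\MIC_p(R_n)$ be the category of finite projective $R_n$-modules with commuting
$A$-linear operators $\nabla_1,\dots,\nabla_d$ which are nilpotent modulo $p$ and satisfy
$\nabla_i(am)=a\nabla_i(m)+p\,\partial_{x_i}(a)m$. The de Rham complex $\DR(M,\nabla)$ is
the Koszul complex of the $\nabla_i$. We take the following as known.

\begin{thm}[{\cite{Ogu22}; \cite[Props.~3.8, 4.9, 4.11]{Wan24}}]\label{thm:local}
Let $(R,x,\phi)$ be a frame on $U$. The self-coproduct of $(R,\phi)$ in $(U/A)_\Prism$ is
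the completed divided power algebra $R^1=R[Y]^\wedge_{\rm pd}$, where $Y=(x'-x)/p$ and a
prime denotes the second factor. Evaluation on $(R,\phi)$ is a tensor equivalence of
exact categories
\[\ev_\phi:\Crys_n(U)\to\MIC_p(R_n),\]
under which the stratification is $m'\mapsto\sum_k\nabla^k(m)Y^{[k]}$. It commutes with
reduction and \'etale localization. The cohomology of a crystal $\mathbb M$ is
functorially computed by $\DR(\ev_\phi\mathbb M)$.
\end{thm}

The ring $R^1$ is obtained by adjoining the divided powers of all $(a'-a)/p$ and
completing, so it does not depend on $x$ or $\phi$. Two liftings $R,R'$ of $U_1$ are
related by an isomorphism inducing the identity on $U_1$. Two such isomorphisms
$\iota_1,\iota_2$ extend uniquely to a map $R^1\to R'$, since
$(\iota_2x-\iota_1x)/p\in pR'$ has divided powers. The stratification then gives
isomorphisms $\iota_2^*M\cong\iota_1^*M$, which are transitive. Hence the categories
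$\MIC_p(R_n)$ glue to a stack on $X_{0,\et}$, and this is $\Conn_n$.

\begin{rmk}
Given $X_{n+1}$, we may use only liftings of $U_{n+1}$ and isomorphisms which are the
identity modulo $p^{n+2}$. The gluing isomorphisms above are then identities, so $\Conn_n$
is the usual stack of $p$-connections on $X_n$. If only $X_n$ is given, they need not be
identities, and $\Conn_n$ is the usual stack twisted by the obstruction to lifting $X_n$
one step further. This is the stack produced by gluing the functors $\ev_\phi$, and we read
\cite[Thm.~1.1]{Wan24} in this sense for finite $n$. The extra step is also assumed in
\cite{Shi15}.
\end{rmk}

\subsection{Phases and covectors}\label{ssec:cov}

Let $t=(t_1,\dots,t_r)$. A \emph{phase} is a series $g\in(t)R[1/p][[t]]$ whose first
derivatives in $x$ and $t$ all lie in $R[[t]]$. Phases form a group $\Ph_r$. The group of
\emph{covectors} is
\[\CW_r=\Ph_r/p(t)R[[t]].\]
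For a covector $f$, let $Df$ be the differential of a representative, reduced modulo $p$.
We write $\partial_xf$ and $\partial_tf$ for its components. The elements of the subgroup
$(t)R_0[[t]]\subset\CW_r$ are called \emph{plain}. They are exactly the covectors killed
by $p$.

Let $B$ be a $p$-complete $p$-torsion free ring. Let $u,v:R[[t]]\to B[[t']]$ be ring maps
which agree on $A$, send $(t)$ into $(t')$, and are congruent modulo $p$. Writing $z=(x,t)$,
Taylor's formula for a phase $g$ reads
\begin{equation}\label{eq:taylor}
v(g)-u(g)=\sum_{k\neq0}u\Big(\frac{\partial^kg}{k!}\Big)\,(v(z)-u(z))^k .
\end{equation}
If $k_i\neq0$, then $k_i\partial^kg/k!$ is a divided derivative of $\partial_ig$, so it is
integral. Thus the $k$-th term is divisible by $p^{|k|}/k_i$. The sum therefore converges
and lies in $p(t')B[[t']]$. For odd $p$, the terms with $|k|\geq2$ are divisible by $p^2$.

It follows that $\CW_r$ depends only on $R_0[[t]]$ with its ideal $(t)$. Covectors can be
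pulled back along $A_0$-algebra maps respecting these ideals, compatibly with $D$. In
particular $\CW(Z_U)$ is defined, as $Z_U=\Spf R_0[[\xi]]$. Coordinate changes are linear in
$\xi$, so the homogeneous components of an element of $\CW(Z_U)$ are well defined.

Suppose that $B$ has a Frobenius lifting $\phi$. Extend it by $\phi(t_j)=t_j^p$, and put
\[\lambda=1-\phi/p .\]
This operator is bijective on $(t)B[1/p][[t]]$, because $\phi$ raises the order in $t$. The
Dieudonn\'e--Dwork lemma says that $u\in1+(t)B[1/p][[t]]$ is integral if and only if
$\phi(u)/u^p\in1+p(t)B[[t]]$. Equivalently, we have an isomorphism of groups
\begin{equation}\label{eq:dwork}
E=\exp\circ\lambda^{-1}:(t)B[[t]]\xrightarrow{\ \cong\ }1+(t)B[[t]].
\end{equation}
For $B=R$, the differential of $\phi$ is divisible by $p$. So $\phi/p$ preserves $\Ph_r$, and
$\lambda$ is bijective on $\Ph_r$.

\section{The key proposition}\label{sec:key}

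Fix a frame. Put $C=R[[t]]$ and $P=C[[z]]$, where $z=(w_1,\dots,w_d,\xi_1,\dots,\xi_d)$.
For $g\in\Ph_r$, let $L(g)$ be the module $C$ with the operators $p\partial+\partial g$,
where $\partial$ runs through the $\partial_{x_i}$ and $\partial_{t_j}$. Its generator should
be thought of as $e^{g/p}$.

Throughout this section, $Q$ is a phase in the variables $(t,z)$ such that
\begin{equation}\label{eq:Q}
Q\equiv-w\cdot\xi\pmod{(t)+(\xi)^2}.
\end{equation}
The operators $\nabla_\partial=p\partial+\partial Q$ on $P$, for the coordinate derivations
$\partial$, commute. We consider
\[H(Q)=P\Big/\sum_{k=1}^{2d}\nabla_{z_k}P\]
with the induced operators $\nabla_{x_i},\nabla_{t_j}$. It plays the role of
$\int e^{Q/p}dz$.

By \eqref{eq:Q}, the $\partial_{z_k}Q$ lie in $(t,z)$ and have invertible Jacobian in $z$.
So they are formal coordinates of $P$ over $C$. Let $\kappa:P\to C$ be the continuous
$C$-algebra map which kills them. We call $\kappa$ the \emph{critical point}. It sends $z$
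into $(t)$, and $\kappa(Q)\in\Ph_r$ by the chain rule.

\begin{lem}\label{lem:koszul}
Let $N$ be a $p$-complete $p$-torsion free abelian group. Let $\nabla_1,\dots,\nabla_l$ be
commuting endomorphisms which form a regular sequence on $N/p$. Then $N/\sum\nabla_iN$ is
$p$-complete and $p$-torsion free. In particular, $H(Q)$ is free over $C$ on the class
of $1$.
\end{lem}
\begin{proof}
An endomorphism which is injective modulo $p$ has $p$-torsion free cokernel. This cokernel is
derived $p$-complete, hence $p$-complete. Now use induction on $l$. The map $C\to H(Q)$ is
bijective modulo $p$, and is therefore bijective.
\end{proof}

\begin{lem}[Morse lemma]\label{lem:morse}
Let $\mathfrak n=(t,z)$, and let $V\in P$ satisfy $V+w\cdot\xi\in\mathfrak n(z)^2$. Then
$V=-w'\cdot\xi'$ for some formal coordinates $(w',\xi')$ over $C$ which generate $(z)$.
\end{lem}
\begin{proof}
If $V+w\cdot\xi\in\mathfrak n^j(z)^2$, write it as $-w\cdot a-b\cdot\xi$ with
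$a_i,b_i\in\mathfrak n^j(z)$. Then $V+(w+b)\cdot(\xi+a)=b\cdot a\in\mathfrak n^{2j}(z)^2$.
Iterate and pass to the limit.
\end{proof}

\begin{prop}[Exact stationary phase]\label{prop:key}
Assume that either {\rm(a)} $p\geq5$, or {\rm(b)} $Q=\log u$ with $u\in1+(t,z)P$.
\begin{enumerate}
\item[(1)] There is a $C$-linear isomorphism $H(Q)\cong L(\kappa(Q))$ respecting the operators.
\item[(2)] Let $\phi$ be any Frobenius lifting of $P$ which extends that of $C$ and preserves
$(t,z)$, and put $\lambda Q=Q-\phi(Q)/p$. Then $\kappa(\partial_{z_k}\lambda Q)\in pC$ for all
$k$, and $\lambda(\kappa Q)=\kappa(\lambda Q)$ in $\CW_r$.
\end{enumerate}
\end{prop}
\begin{proof}
For Item (1): The module $H(Q)$ is the cokernel of
$pd+dQ\wedge:\Omega^{2d-1}_{P/C}\to\Omega^{2d}_{P/C}$. A derivation $\partial$ of $C$ acts on it
by $p\,\mathrm{Lie}_{\tilde\partial}+\tilde\partial(Q)$, where $\tilde\partial$ extends
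$\partial$ to $P$. By Cartan's formula, the choice of $\tilde\partial$ does not matter. So we are
free to change the coordinates $z$. Subtracting $\kappa(Q)$ from $Q$ tensors $H(Q)$ with
$L(-\kappa Q)$. We may thus assume that $\kappa(z)=0$ and $Q\in(z)^2$, and must show that
$H(Q)\cong L(0)$.

The quadratic part of $Q$ in $z$ has coefficients in $C$. In case (a) this holds because $2$ is
invertible, and in case (b) because it is also the quadratic part of $u$. Modulo $t$ it is
$-w\cdot\xi$ plus a quadratic form in $\xi$. We remove the latter by adding linear forms in $\xi$
to the $w_i$.

In case (b), Lemma \ref{lem:morse} applied to $u-1$ lets us assume $Q=\log(1-w\cdot\xi)$. Then
$\nabla_{x_i}$ and $\nabla_{t_j}$ kill the generator $1$, and we are done.

In case (a), apply Lemma \ref{lem:morse} to the quadratic part. We get
$Q=-w\cdot\xi+Q'$, where $Q'=\sum_{|k|\geq3}Q_kz^k$ and $k_iQ_k\in C$ for all $i$. Put
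$C'=C[\varpi]/(\varpi^2-p)$. Map $P$ to the $p$-completed polynomial ring
$P'=C'\langle v',v''\rangle$ by $w=\varpi v'$ and $\xi=\varpi v''$. The term of index $k$ in
$Q'/p$ is divisible by $\varpi$ to the power
\[|k|-2-2\lfloor\log_p|k|\rfloor .\]
As $p\geq5$, this exponent is at least $1$ for $|k|\geq3$, and it tends to infinity. So
$Q'/p\in\varpi P'$. Since $\frac12>\frac1{p-1}$, the series $e^{Q'/p}$ converges to an element of
$1+\varpi P'$.

Let $\mu:P'\to C'$ be the continuous $C'$-linear map sending $(v')^k(v'')^l$ to $k!$ if $k=l$, and
to $0$ otherwise. It kills the images of $\partial_{v'_i}-v''_i$ and $\partial_{v''_i}-v'_i$. For
$a\in P$ we have
\[e^{Q'/p}\,\nabla_{w_i}a=\varpi(\partial_{v'_i}-v''_i)(e^{Q'/p}a),\]
and symmetrically for $\xi_i$. For $\partial=\partial_{x_i},\partial_{t_j}$ we have
$e^{Q'/p}\nabla_\partial a=p\partial(e^{Q'/p}a)$. Compose $a\mapsto\mu(e^{Q'/p}a)$ with the
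projection $C'=C\oplus\varpi C\to C$. This gives a horizontal map $H(Q)\to L(0)$ which sends $1$
into $1+pC$. It is an isomorphism by Lemma \ref{lem:koszul}.

For Item (2): Since $\phi(C)\subset C$, we have
\[\partial_{z_k}\lambda Q=\partial_{z_k}Q-\sum_l\phi(\partial_{z_l}Q)\,
\frac{\partial_{z_k}\phi(z_l)}{p}.\]
As $\phi(\partial_{z_l}Q)\equiv(\partial_{z_l}Q)^p$ modulo $p$, the first assertion follows.

Next, $\lambda(\kappa Q)-\kappa(\lambda Q)=(\kappa\phi(Q)-\phi\kappa(Q))/p$. The maps $\kappa\phi$
and $\phi\kappa$ agree on $C$ and are congruent modulo $p$, and $\phi\kappa$ kills the
$\partial_{z_k}Q$. So the expansion \eqref{eq:taylor} around $\phi\kappa$ has no linear term. For
odd $p$ this gives $\kappa\phi(Q)\equiv\phi\kappa(Q)$ modulo $p^2$, as required. In case (b) the
same expansion for the integral element $u$ gives $\kappa\phi(u)\equiv\phi\kappa(u)$ modulo $p^2$
for every $p$, and we take logarithms.
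\end{proof}

\section{Autoequivalences as contact transformations: Local construction}\label{sec:local}

Fix a small $U$ and a frame $(R,x,\phi)$. An \emph{autoequivalence} of $\Conn$ over $U$ is a system
as in Definition \ref{dfn:simpson} with target $\Conn_n$. To treat all primes together, we let
\emph{admissible} mean ``arbitrary'' if $p\geq5$ and ``plain'' if $p\leq3$.

\subsection{Families of rank one objects}

A \emph{family} of $p$-connections is a free $R[[t]]$-module $L$ of rank one, with commuting
operators $\nabla_{x_i},\nabla_{t_j}$ satisfying the Leibniz rule for
$p\partial_{x_i},p\partial_{t_j}$, and with a trivialization of the $p$-connection $L/(t)L$.

A family can be described inside the categories $\Conn_n(U)$. It is the system of objects
$L_{n,m}=L/(p^{n+1},(t)^m)$, with the morphisms $t_j$ and $\nabla_{t_j}:L_{n,m+1}\to L_{n,m}$ subject
to their commutation relations. Freeness amounts to the exactness of
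\[0\to(t)^m/(t)^{m+1}\otimes\cO\to L_{n,m+1}\to L_{n,m}\to0.\]
The same description defines families of prismatic crystals. The functors $\ev_\phi$, Simpson
correspondences and autoequivalences all carry families to families.

\begin{lem}\label{lem:family}
\begin{enumerate}
\item[(1)] The map $f\mapsto L_\phi(f):=L(\lambda^{-1}f)$ is a bijection from $\CW_r$ to the set of
isomorphism classes of families of $p$-connections.
\item[(2)] To $f\in\CW_r$ is attached a family $\cE(f)$ of prismatic crystals, independent of the
frame, such that $\ev_\phi\cE(f)\cong L_\phi(f)$ for every frame.
\end{enumerate}
\end{lem}
\begin{proof}
For Item (1): In a basis lifting $1$, the operators are given by a closed one-form whose pullback to
$t=0$ vanishes. By the Poincar\'e lemma in $t$ over $R[1/p]$, this form is $dg$ for a unique phase
$g$. A change of basis adds $p\log u$ to $g$, with $u\in1+(t)R[[t]]$ arbitrary. By \eqref{eq:dwork},
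it adds an arbitrary element of $p(t)R[[t]]$ to $\lambda g$.

For Item (2): Let $B$ be a prism in $(U/A)_\Prism$; it is $p$-torsion free. Lift $R_0\to B/p$ to an
$A$-algebra map $R\to B$. By \eqref{eq:taylor}, the image of $f$ is a well-defined coset of
$p(t)B[[t]]$ in $(t)B[1/p][[t]]$. Let $\cE(f)(B)$ be the $B[[t]]$-module with one generator $e_a$ for
each $a$ in this coset, and with relations and operators
\[e_{a+pb}=E(b)\,e_a\quad(b\in(t)B[[t]]),\qquad
\nabla_{t_j}e_a=\partial_{t_j}(\lambda^{-1}a)\,e_a .\]
Here $\partial_{t_j}\lambda^{-1}a=\sum_{l\geq0}t_j^{p^l-1}\phi^l(\partial_{t_j}a)$ is integral. The
operators respect the relations because $\log E(b)=\lambda^{-1}b$. This module is free of rank one and
functorial in $B$, so it defines a family.

Represent $f$ by a phase and put $g=\lambda^{-1}f$. Over $R^1$, the two pullbacks of $e_f$ are related by
\[e_{f'}=E\big((f'-f)/p\big)\,e_f=\exp\big((g'-g)/p\big)\,e_f .\]
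The coefficient of $Y_i$ in this exponential is $\partial_{x_i}g$. Hence $\ev_\phi\cE(f)\cong L(g)$.
\end{proof}

\subsection{Contact transformations}

A \emph{contact transformation} of $Z_U$ is a pair $c=(\beta,S)$, where $\beta$ is an $A_0$-automorphism
which is the identity on the zero section, $S\in\CW(Z_U)$, and $\beta^*\eta=\eta+DS$. It is \emph{plain}
if $S$ is. Contact transformations form a group $\cG(U)$ under
$(\beta_1,S_1)(\beta_2,S_2)=(\beta_1\beta_2,S_2+\beta_2^*S_1)$.

For a phase or covector $f$, let $s_f:\Spf R_0[[t]]\to Z_U$ be the map over $U$ given by
$\xi=\partial_xf$. Then $\rho=(\pi\beta s_f,t)$ is an automorphism of $\Spf R_0[[t]]$, being the identity
modulo $t$. Define a covector $c\cdot f$ by
\begin{equation}\label{eq:action}
\rho^*(c\cdot f)=f+s_f^*S .
\end{equation}
This does not involve the frame. We call $\psi\in\CW(Z_U)$ \emph{generating} if it is represented by
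$x\cdot\xi+G$ with $G\in(\xi)^2$. Equivalently, $\partial_\xi\psi\equiv x$ modulo $(\xi)$.

\begin{lem}\label{lem:contact}
\begin{enumerate}
\item[(1)] Formula \eqref{eq:action} defines an action of $\cG(U)$ on $\CW_r$.
\item[(2)] The map $c\mapsto\psi_c:=c\cdot(x\cdot\xi)$ is a bijection from $\cG(U)$ to the set of
generating covectors. Moreover $c$ is plain if and only if $\psi_c$ is.
\item[(3)] Let $(y,\xi)$ be an $R_0[[t]]$-point of $Z_U$, congruent to $(x,0)$ modulo $t$, such that
$\xi=(\partial_xf)(y,t)$ and $y=(\partial_\xi\psi_c)(x,\xi)$. Then
\[c\cdot f=\psi_c(x,\xi)-y\cdot\xi+f(y,t).\]
\end{enumerate}
\end{lem}
\begin{proof}
We have $Df=s_f^*\eta+\partial_tf\cdot dt$. Applying $D$ to \eqref{eq:action} therefore gives
$\rho^*D(c\cdot f)=(\beta s_f)^*\eta+\partial_tf\cdot dt$. The forms $d\rho^*x_i,dt_j$ are a basis.
Comparing coefficients, we find
\begin{equation}\label{eq:graph}
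s_{c\cdot f}\circ\rho=\beta\circ s_f,\qquad \rho^*\partial_t(c\cdot f)=\partial_tf .
\end{equation}
Item (1) follows from the first identity.

Take $t=\xi$ and $f=x\cdot\xi$, so that $s_f=\id$, and write $\rho_c$ for the corresponding $\rho$. Then
\eqref{eq:action} and \eqref{eq:graph} say that
\begin{equation}\label{eq:gen}
\rho_c^{-1}(x,\xi)=(\partial_\xi\psi_c,\xi),\qquad\beta=s_{\psi_c}\circ\rho_c,\qquad
S=\rho_c^*\psi_c-x\cdot\xi .
\end{equation}
So $\psi_c$ is generating and determines $c$. Conversely, let $\psi$ be generating. Since the coordinates
$x$ are \'etale, \eqref{eq:gen} defines $\rho_c$, $\beta$ and $S$. The map $\beta$ is an automorphism because
$\partial_x\psi\equiv\xi$ modulo $(\xi)^2$. Finally
$DS=(\beta^*\eta+x\cdot d\xi)-(\eta+x\cdot d\xi)$. This proves (2).

In (3), the hypotheses say that $(y,\xi)=s_f(y,t)$ and $(x,\xi)=\rho_c(y,\xi)$. Hence $(x,t)=\rho(y,t)$, and
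$\psi_c(x,\xi)-y\cdot\xi=S(y,\xi)$ by \eqref{eq:gen}. The assertion is now \eqref{eq:action} evaluated at
$(y,t)$.
\end{proof}

\subsection{Classification of autoequivalences}

Let $\cA$ be the ring of series $\sum_ka_k\theta^k$ with $a_k\in R$, where $\theta_1,\dots,\theta_d$ commute and
$\theta_ia=a\theta_i+p\,\partial_{x_i}a$. It is $p$-complete and $p$-torsion free, and $\cA/p=R_0[[\theta]]$. Put
$\fm=\ker(\cA\to R_0)$. For finite $n$, an object of $\Conn_n(U)$ is an $\cA/p^{n+1}$-module which is finite
projective over $R_n$ and is killed by a power of $\fm$.

Put $\Psi_0=\lambda^{-1}(x\cdot\xi)$ and $K=L(\Psi_0)$. This is a family with parameters $\xi$, and
$\Psi_0\equiv x\cdot\xi$ modulo $(\xi)^2$.

\begin{lem}\label{lem:rigid}
Let $\Theta$ be an autoequivalence of $\Conn$ over $U$.
\begin{enumerate}
\item[(1)] We have $\Theta K\cong L_\phi(\psi)$ for a generating covector $\psi$.
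\item[(2)] If $\Theta K\cong K$ as families, there is a unique isomorphism $\id\cong\Theta$ of autoequivalences.
\end{enumerate}
\end{lem}
\begin{proof}
For Item (1): On $L(g)/(p,\xi)=R_0$, the operator $\nabla_{\xi_i}$ is multiplication by the coefficient of $\xi_i$
in $g$, which is also its coefficient in $\lambda g$. For $K$ this coefficient is $x_i$. The same holds for
$\Theta K$, since $\Theta$ acts trivially on $\End(\cO/p)$.

For Item (2): Modulo $p$, the ring $\cA$ acts on $K$ through the isomorphism $R_0[[\theta]]\to R_0[[\xi]]$ given by
$\theta\mapsto\partial_x\Psi_0$. So $K$ is a free $\cA$-module on the generator $1$. Put
$\Lambda=\End_\cA(K)\cong\cA^{\rm op}$. Then $\Lambda/p=R_0[[\xi]]$, acting by multiplication. The elements $\xi_i$
and $\nabla_{\xi_i}$ belong to $\Lambda$. As $\xi_i\cdot1\in\fm K$, we have $(\xi)^mK\subset\fm^mK$. Consequently
\begin{equation}\label{eq:prorep}
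M=\Hom_\cA(K,M)=\varinjlim_m\Hom(K_{n,m},M)\qquad(M\in\Conn_n(U)).
\end{equation}
It also follows that $\Lambda/p^{n+1}$ is the endomorphism ring of the pro-object $(K_{n,m})_m$. The
$\cA$-module structure of $M$ is given by precomposition with $\Lambda$.

Fix an isomorphism of families $\Theta K\cong K$. Then $\Theta$ induces an $A$-algebra automorphism $\tau$ of
$\Lambda$. By \eqref{eq:prorep} it also induces natural $\tau$-semilinear bijections $M\to\Theta M$. We claim that
$\tau=\id$.

The automorphism $\tau$ fixes $\xi_i$ and $\nabla_{\xi_i}$, and it is the identity on $\Lambda/(p,\xi)=R_0$. The
class $b_i$ of $\nabla_{\xi_i}$ in $\Lambda/p$ is congruent to $x_i$ modulo $(\xi)$. So $R_0[\xi]/(\xi)^m$ is
\'etale over $A_0[b,\xi]/(\xi)^m$, and hence $\tau\equiv\id$ modulo $p$. Suppose that $\tau\equiv\id$ modulo $p^j$,
with $j\geq1$. Then $(\tau-\id)/p^j$ induces an $A_0$-derivation of $\Lambda/p$ which kills $b$ and $\xi$, and such
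a derivation vanishes. The claim follows by induction.

The bijections $M\to\Theta M$ are therefore $\cA$-linear. They commute with reduction and respect the
identification of $\cO$. Performing the same construction over each affine \'etale $U'\to U$ gives
$\id\cong\Theta$.

For uniqueness, an automorphism of the identity acts on $K$ by multiplication by some $u\in1+(\xi)R[[\xi]]$. It
commutes with the $\nabla_{\xi_i}$, so $u=1$. By \eqref{eq:prorep} the automorphism is trivial.
\end{proof}

\begin{prop}\label{prop:quant}
For each admissible $c\in\cG(U)$ there is an autoequivalence $\Theta_c$, unique up to unique isomorphism, such that
\begin{equation}\label{eq:quant}
\Theta_cL_\phi(f)\cong L_\phi(c\cdot f)
\end{equation}
for all admissible covectors $f$ over all affine \'etale $U'\to U$. It is restriction of scalars along an
automorphism of $\cA$, and it preserves ranks. If $p\geq5$, then $c\mapsto\Theta_c$ is an isomorphism from $\cG(U)$
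to the group of isomorphism classes of autoequivalences.
\end{prop}
\begin{proof}
Uniqueness follows from Lemma \ref{lem:rigid}(2). Once existence is known, the last assertion follows from Lemmas
\ref{lem:contact} and \ref{lem:rigid}. We construct $\Theta_c$ in three steps.

\emph{Step 1: a bimodule.} Represent $\psi_c$ by a phase congruent to $x\cdot\xi$ modulo $(\xi)^2$, chosen integral
if $c$ is plain. Put $\Psi_1=\lambda^{-1}\psi_c$. Identify the completion of $R\widehat\otimes_AR$ along the diagonal
with $R[[w]]$, the two sets of coordinates being $x$ and $y=x+w$. Put
\[N=R[[w,\xi]],\qquad Q_0=\Psi_1(x,\xi)-\Psi_0(y,\xi).\]
Form the operators $\nabla_\partial=p\partial+\partial Q_0$ in the coordinates $(x,y,\xi)$. Let $\cA$ act on $N$ on the
left by $a\mapsto a(x)$ and $\theta_i\mapsto\nabla_{x_i}$, and on the right by $a\mapsto a(y)$ and
$\theta_i\mapsto-\nabla_{y_i}$. Series in $\theta$ converge, because these operators raise the $(p,\xi)$-adic order.
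The two actions commute with each other and with the $\nabla_{\xi_i}$. So we obtain a bimodule
\[\cB=N\Big/\sum_i\nabla_{\xi_i}N .\]

We have $\partial_{\xi_i}Q_0\equiv-w_i$ modulo $(\xi)$. By Lemma \ref{lem:koszul}, $\cB$ is $p$-complete and
$p$-torsion free. The ring $\cB/p=R_0[[w,\xi]]/(\partial_\xi Q_0)$ is identified with $R_0[[\xi]]$ through either $x$
or $y$. On either side, $\theta$ acts on it as $\xi$ modulo $(\xi)^2$. Hence $a\mapsto a\cdot1$ and $a\mapsto1\cdot a$
are bijections $\cA\to\cB$, as they are so modulo $p$. The rule
\[a\cdot1=1\cdot\sigma(a)\]
defines an $A$-algebra automorphism $\sigma$ of $\cA$. It preserves $\fm$ and induces the identity on $\cA/\fm$. Put
$\Theta_cM=\cB\otimes_\cA M$. This is $M$ with $\cA$ acting through $\sigma$.

\emph{Step 2: $\Theta_c$ preserves vector bundles.} Let $M\in\Conn_n(U)$. For large $m$, the module $M/p$ is finitely
presented over $R_0[\theta]/(\theta)^m$. This ring is finite free over $R_0$ through both the inclusion and $\sigma$, and
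the two maps agree modulo a nilpotent ideal. On a fibre over $\Spec A_0$, the ring $R_0$ is regular. There a module is
locally free of rank $e$ exactly when it is maximal Cohen--Macaulay and has length $e$ at the generic points. These
conditions do not depend on which of the two maps is used.

Since $M/p$ is flat over $A_0$, the fibrewise flatness criterion shows that $\Theta_cM/p$ is finite projective over $R_0$,
of the same rank as $M$. Since $M$ is flat over $\mathbb Z/p^{n+1}$, the module $\Theta_cM$ is finite projective over $R_n$.
The same applies to $\sigma^{-1}$, so $\Theta_c$ is an equivalence of exact categories. The formation of $\sigma$ commutes
with \'etale maps $R\to R'$, and pullback of $p$-connections is extension of scalars between the corresponding rings $\cA$.
Thus $\Theta_c$ is an equivalence of stacks.

\emph{Step 3: the action on families.} Represent $f$ by a phase, chosen integral if $f$ is plain. Put $g=\lambda^{-1}f$ and
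\[Q=\Psi_1(x,\xi)-\Psi_0(y,\xi)+g(y,t).\]
It satisfies \eqref{eq:Q}. If $p\leq3$, it is the logarithm of a unit by \eqref{eq:dwork}. So Proposition \ref{prop:key}
applies.

Almost all $\theta^k$ kill $L(g)_{n,m}$. Hence $\cB\otimes_\cA L(g)_{n,m}$ is the quotient of $N\otimes_{y,R}L(g)_{n,m}$ by
the images of the operators $\nabla_{\xi_i}\otimes1$ and $\nabla_{y_i}\otimes1+1\otimes\theta_i$. This quotient is
$H(Q)/(p^{n+1},(t)^m)$, with its operators. Note that differentiating in $x$ with $y$ fixed or with $w$ fixed gives the same
operator on $H(Q)$. Therefore
\[\Theta_cL(g)\cong H(Q)\cong L(\kappa Q).\]
The case $r=0$ provides an isomorphism $\Theta_c\cO\cong\cO$, which makes $\Theta_c$ an autoequivalence. After rescaling by a
horizontal unit of $R$, the displayed isomorphism respects the trivializations modulo $t$.

Equip $R[[w]]$ with the Frobenius lifting $\phi\otimes\phi$. Then $\lambda Q=\psi_c(x,\xi)-y\cdot\xi+f(y,t)$. By Proposition
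\ref{prop:key}(2), the reduction of $\kappa$ satisfies the hypotheses of Lemma \ref{lem:contact}(3), and
\[\lambda(\kappa Q)=\kappa(\lambda Q)=c\cdot f\quad\text{in }\CW_r.\]
This proves \eqref{eq:quant}.
\end{proof}

\section{Prismatic crystals as $p$-connections: Globalization}\label{sec:global}

\subsection{Changing the Frobenius lifting}

Let $(\alpha,S)$ be an admissible contact Frobenius lifting. Put $\tilde S_F=S_F$ for odd $p$, and $\tilde S_F=S_F+S_F^2$ for
$p=2$. In both cases $D\tilde S_F=DS_F$, and $S_F\mapsto\tilde S_F$ is a bijection on admissible covectors.

Call a phase $g$ admissible if $\lambda g$ is. For $p\leq3$ this means that $g=\log u$ with $u\in1+(t)R[[t]]$, so the
condition does not depend on $\phi$. Given a frame $(R,x,\phi)$, let $F$ be the reduction of $\phi$ modulo $p^2$. For
admissible $g$, define a covector $[g]$ by
\begin{equation}\label{eq:bracket}
\rho_g^*[g]=g-\frac{\phi(g)}p+s_g^*\tilde S_F,\qquad\rho_g=(\pi\alpha s_g,t).
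\end{equation}

\begin{lem}\label{lem:indep}
\begin{enumerate}
\item[(1)] The covector $[g]$ does not depend on $\phi$ or $x$. It is invariant under isomorphisms of liftings $R$ which induce
the identity on $U_1$.
\item[(2)] Fix a frame. The formula $c=(\alpha\alpha_F^{-1},(\alpha_F^{-1})^*\tilde S_F)$ gives a bijection from the admissible
contact Frobenius liftings of $U_1$ to the admissible elements of $\cG(U)$. We have $[g]=c\cdot\lambda g$.
\end{enumerate}
\end{lem}
\begin{proof}
For Item (1): Formula \eqref{eq:bracket} does not involve coordinates and is compatible with transport of structure. So only the
choice of $\phi$ matters. Let $\phi'$ be another choice, reducing to $F+ph$. For odd $p$, formula \eqref{eq:taylor} gives
\[\frac{\phi'(g)-\phi(g)}p\equiv\sum_ih_i\,(\partial_{x_i}g)^p=s_g^*h\pmod p.\]
For $p=2$, write $g=\log u$. Then $\phi'(u)/\phi(u)=1+2v$ with $v\equiv s_g^*h$ modulo $2$. The left side is now
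$\frac12\log(1+2v)$, which is congruent to $s_g^*(h+h^2)$. In both cases this equals $s_g^*(\tilde S_{F+ph}-\tilde S_F)$, so the
two changes in \eqref{eq:bracket} cancel.

For Item (2): On $U$, the rule $S$ is determined by the single covector $S_F$. Since $\zeta_{F+ph}=\zeta_F+dh$, the second equation
in \eqref{eq:contact} holds for all liftings once it holds for $F$. It reads $\alpha^*\eta=\alpha_F^*\eta+D\tilde S_F$, which says
that $c\in\cG(U)$. Moreover
\[\partial_{x_j}\lambda g\equiv\partial_{x_j}g-\sum_i(\partial_{x_i}g)^p\,\frac{\partial_{x_j}\phi(x_i)}p\pmod p,\]
that is, $s_{\lambda g}=\alpha_F\circ s_g$. With this, \eqref{eq:action} for $c\cdot\lambda g$ becomes \eqref{eq:bracket}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}(1) and (3)}\label{ssec:proof1}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(1)}]
For a small $U$ with a frame, let $c$ be as in Lemma \ref{lem:indep}(2) and put $\Phi_U=\ev_\phi^{-1}\circ\Theta_c$. This is a rank
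preserving Simpson correspondence over $U$. By Lemma \ref{lem:family} and Proposition \ref{prop:quant},
\begin{equation}\label{eq:char}
\Phi_U(L(g))\cong\cE([g])
\end{equation}
for all admissible phases $g$ over all affine \'etale $U'\to U$. By Lemma \ref{lem:rigid}(2), this property determines $\Phi_U$ up to
unique isomorphism. By Lemma \ref{lem:indep}(1), it does not involve the frame. So the $\Phi_U$ are uniquely isomorphic on overlaps,
and uniqueness gives the cocycle condition. They glue to the required $\Phi$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(3)}]
Over a framed $U$, composition with $\ev_\phi$ identifies Simpson correspondences with autoequivalences. So
$(\alpha,S)\mapsto\Phi$ is bijective over $U$, by Proposition \ref{prop:quant} and Lemma \ref{lem:indep}(2). These bijections commute
with localization, by \eqref{eq:char}. A contact Frobenius lifting of $X_1$ is a compatible system of such liftings over the small $U$.
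The same holds for isomorphism classes of Simpson correspondences, because these have no nontrivial automorphisms. Hence the global map
is bijective.
\end{proof}

\begin{rmk}\label{rmk:small}
The family $L_\phi(f)$ has trivial $p$-th tensor power exactly when $f$ is plain. If a Simpson correspondence preserves such families,
then the covector $\psi$ in Lemma \ref{lem:rigid}(1) is plain. So for every $p$, the proof above gives a bijection between plain contact
Frobenius liftings and Simpson correspondences preserving $p$-torsion families.
\end{rmk}

\begin{rmk}\label{rmk:infty}
Let $\Phi_\infty:\Conn_\infty\to\Crys_\infty$ be an $A$-linear equivalence of stacks of exact categories which preserves $\cO$. A morphism
$u:M/p^n\to M'/p^n$ is the same as an isomorphism class of extensions $0\to M'\to N\to M\to0$ equipped with a map $N\to M'$ restricting to
$p^n$ on $M'$. Indeed, take $N=\{(m,m'):m'\equiv u(m)\}$. Composition corresponds to fibre product. So $\Phi_\infty$ induces compatible
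equivalences between the full subcategories formed by reductions. Suppose that it induces the identity on $\mathcal End(\cO/p)$. The proof
of Lemma \ref{lem:rigid} applies to these subcategories, as they contain the $K_{n,m}$. Hence, for $p\geq5$, the equivalence $\Phi_\infty$
comes from a unique contact Frobenius lifting.
\end{rmk}

\subsection{The proof of Theorem \ref{thm:main}(2)}\label{ssec:proof2}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(2)}]
First let $n$ be finite. The rings $\cA/p^{n+1}$ glue to a sheaf $\cA_n$ on $X_n$, the completed ring of $p$-differential operators. Consider
the Spencer resolution $\cA_n\otimes\bigwedge^\bullet\cT_{X_n}\to\cO$, which locally is the Koszul complex of right multiplication by the
$\theta_i$. Put
\[J^j=\mathcal Hom^{\rm cont}_{\cO}\big(\cA_n\otimes{\textstyle\bigwedge^j}\cT_{X_n},M\big).\]
Then $M\to J^\bullet$ is a complex of modules with $p$-connection on $X_n$. The horizontal sections of $J^\bullet$ are the $\cA_n$-linear maps,
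and they form the complex $\DR(M,\nabla)$.

On a framed $U$, let $Y^{[k]}$ be dual to $\theta^k$. Then $J^\bullet=M[Y]_{\rm pd}\otimes\bigwedge^\bullet(dY)$, with differential $d_Y$ and
$p$-connection $\nabla_i-\partial_{Y_i}$. The divided power Poincar\'e lemma has two consequences.
\begin{enumerate}
\item[(i)] The part of $J^\bullet$ of total degree at most $m$ in $Y$ and $dY$ is a finite resolution of $M$ in $\Conn_n(U)$.
\item[(ii)] Each $J^j$ has no higher de Rham cohomology on $U$. Indeed, the finite sum $\sum_kY^{[k]}\nabla^k$ is an additive automorphism of $J^j$
which conjugates $\nabla_i-\partial_{Y_i}$ to $-\partial_{Y_i}$.
\end{enumerate}

Objects of $\Conn_n(U)$ are finitely presented modules. So $\Phi_n$ extends canonically to their filtered colimits, compatibly with localization.
By (i), we obtain a resolution $\Phi_n(M)\to\Phi_n(J^\bullet)$ by sheaves on $(X_0/A)_\Prism$. Full faithfulness and $\Phi_n(\cO)=\cO$ give
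\[\nu_*\Phi_n(J^\bullet)=\mathcal Hom(\cO,J^\bullet)=\DR(M,\nabla).\]

It remains to show that $\Phi_n(J^j)$ is $\nu_*$-acyclic. Cohomology on $(U/A)_\Prism$ commutes with filtered colimits, since the final object is
covered by $(R,\phi)$, whose \v Cech nerve consists of objects of the site. By Theorem \ref{thm:local}, the cohomology of $\Phi_n(J^j)$ over $U$ is
thus the de Rham cohomology of $\Theta_cJ^j$. By the Spencer resolution, this is $\mathrm{Ext}^*_{\cA/p^{n+1}}(R_n,\Theta_cJ^j)$. Now $\Theta_c$ is
restriction along a ring automorphism, and $\Theta_cR_n\cong R_n$. So these groups are the groups $\mathrm{Ext}^*_{\cA/p^{n+1}}(R_n,J^j)$, which vanish
in positive degrees by (ii).

The resolutions are functorial in $M$ and commute with reduction. The case $n=\infty$ follows by taking derived limits.
\end{proof}

\subsection{Tensor products}

\begin{prop}\label{prop:tensor}
Let $\Phi$ be attached to an admissible $(\alpha,S)$. If $(\alpha,S)$ comes from a Frobenius lifting on $X_1$, then $\Phi$ is the tensor equivalence of
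\cite{Wan24}. Conversely, if $\Phi_0$ is a tensor functor, then $\Fr$ lifts to $X_1$.
\end{prop}
\begin{proof}
In the first case, use frames which extend the given lifting. Then $c=1$ and $\Phi_U=\ev_\phi^{-1}$. For two such frames, \cite[Prop.~3.8]{Wan24} identifies
the coproduct of $(R,\phi)$ and $(R,\phi')$ with $R[Y]^\wedge_{\rm pd}$. Setting $Y=0$ gives a tensor isomorphism $\ev_\phi\cong\ev_{\phi'}$. By uniqueness it
is our gluing isomorphism.

Conversely, a tensor functor $\Phi_0$ is linear over $\mathcal End(\cO)=\cO_{X_0}$. Use the notation from the proof of Proposition \ref{prop:quant}. Testing on
the modules $R_0[\theta]/(\theta)^m$ shows that $\sigma$ fixes $R_0$ modulo $p$. So $w=0$ in $\cB/p$, which means that $\partial_\xi(\Psi_1-\Psi_0)\equiv0$ modulo
$p$. The operator $\lambda$ preserves this condition, so $\partial_\xi\psi_c=x$. By \eqref{eq:gen}, $\alpha$ commutes with $\pi$. By \eqref{eq:contact}, the form
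$DS_F$ has no $d\xi$ component.

Let $G$ be a homogeneous phase representing the component $S_{F,p}$ of degree $p$ of $S_F$. Euler's identity $pG=\sum\xi_i\partial_{\xi_i}G$ shows that $G$ is
integral. Its reduction is killed by the $\partial_{\xi_i}$, so $S_{F,p}\in\Fr^*\cT$. The local Frobenius lifting $F-pS_{F,p}$ does not depend on $F$, and is
therefore global.
\end{proof}

\section{Remarks on the existence of contact Frobenius liftings}\label{sec:remarks}

For $m\geq2$, let $\cG^m(U)$ be the set of $c$ such that $\psi_c=x\cdot\xi+G$ with $G\in(\xi)^m$. Write $G_m$ for the component of $G$ of degree $m$.

\begin{lem}\label{lem:filtration}
For $c\in\cG^m(U)$ and $f\in\CW_r$ we have $c\cdot f\equiv f+s_f^*G_m$ modulo terms of order $m+1$ in $t$. The $\cG^m$ are normal subgroups, independent of
coordinates, and $\cG=\cG^2=\varprojlim\cG/\cG^m$. The map $c\mapsto G_m$ canonically identifies $\cG^m/\cG^{m+1}$ with the group of homogeneous covectors of degree
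$m$. For plain transformations this quotient is $\Sym^m\cT$.
\end{lem}
\begin{proof}
Choose representatives, and solve $w=\partial_\xi G(x,\xi)$ and $\xi=\partial_xf(x+w,t)$ in $(t)R[[t]]$ by iteration. Lemma \ref{lem:contact}(3) gives
\[c\cdot f=G(x,\xi)+f(x+w,t)-w\cdot\partial_xf(x+w,t).\]
Here $w$ has order at least $m-1$, and $\xi-\partial_xf(x,t)$ has order at least $m$. The last two terms add up to $f$ modulo order $2m-1\geq m+1$. The first is
$s_f^*G_m$ modulo order $m+1$. This proves the congruence.

The action \eqref{eq:action} preserves congruences modulo order $m$. By what we have shown, $\cG^m$ is the kernel of the action on covectors modulo order $m$. The
remaining assertions follow from the congruence and Lemma \ref{lem:contact}(2).
\end{proof}

\begin{prop}\label{prop:dual}
If $p\geq5$ and $X_1$ admits a Simpson correspondence, then it admits one which commutes with duals.
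\end{prop}
\begin{proof}
By Euler's identity, homogeneous covectors of degree $m$ are killed by $pm$. So $\cG(U)$ is an inverse limit of groups of $p$-power exponent, and its elements have unique
square roots. By Proposition \ref{prop:quant} and gluing, the same holds for global autoequivalences of $\Conn$.

Write $\Phi^\vee(M)=\Phi(M^\vee)^\vee$, and likewise for autoequivalences. We have $\Phi^\vee=\Phi\Theta$ for some $\Theta$, and dualizing again gives
$\Theta^\vee=\Theta^{-1}$. By uniqueness of square roots, $(\Theta^{1/2})^\vee=\Theta^{-1/2}$. Hence $\Phi\Theta^{1/2}$ is self-dual.
\end{proof}

We next construct contact Frobenius liftings on torus quotients. The torus is allowed to be trivial.

\begin{prop}\label{prop:exist}
Let $A=W(k)$ with $k$ algebraically closed. Let $Y_1$ be smooth and projective over $A_1$, with an action of a split torus $\mathbb T$, and assume that
$H^1(Y_0,\Sym^m\cT_{Y_0})=0$ for all $m\geq p$. If some stable open subscheme of $Y_1$ is a $\mathbb T$-torsor over $X_1$, then $X_1$ has a plain contact Frobenius
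lifting.
\end{prop}
\begin{proof}
We work first on $Y_1$, and let $\cG$ now denote the sheaf of plain contact transformations. Plain contact Frobenius liftings form a $\cG$-torsor under
$(\beta,S')\cdot(\alpha,S)=(\beta\alpha,S+\alpha^*S')$. The local sections given by two Frobenius liftings differ by a pair $(\beta,S')$ with $\pi\beta=\pi$ and
$S'\in I^p$. By \eqref{eq:action}, such a pair lies in $\cG^p$. So the torsor has a canonical section modulo $\cG^p$. The obstruction to lifting a section modulo $\cG^m$
to one modulo $\cG^{m+1}$ lies in $H^1(Y_0,\Sym^m\cT_{Y_0})=0$. The lifts form an affine space under the finite-dimensional space $H^0(Y_0,\Sym^m\cT_{Y_0})$.

Let $\Gamma\subset\mathbb T(A_1)$ consist of the Teichm\"uller lifts of the torsion points of $\mathbb T(k)$. It is an increasing union of finite groups of order prime to
$p$, and it acts affinely on the lifts of an invariant section. Each finite subgroup fixes a nonempty affine subspace, by averaging. These subspaces stabilize, so $\Gamma$
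has a fixed point. In the limit we get a $\Gamma$-invariant plain contact Frobenius lifting $(\alpha,S)$ of $Y_1$.

Let $U$ be small in $X_0$, and suppose that the torsor over it is $U_1\times\mathbb T$. Let $z_j$ be coordinates on $\mathbb T$, and write the Liouville form as
$\xi\cdot dx+\sum\mu_j\,d\log z_j$. Extend a Frobenius lifting $F$ of $U_1$ to $F^+$ by $z_j\mapsto z_j^p$. Then $F^+$ commutes with $\Gamma$. As $\Gamma$ is dense in
$\mathbb T_k$, the automorphism $\alpha$ is $\mathbb T$-equivariant and $S_{F^+}$ is $\mathbb T$-invariant. Contracting \eqref{eq:contact} with the generators of the
$\mathbb T$-action gives
\[\alpha^*\mu_j=\mu_j-\mu_j^p .\]
So $\alpha$ preserves $\{\mu=0\}=Z_U\times\mathbb T$. The restrictions of $\alpha$ and $S_{F^+}$ descend to $Z_U$, where they satisfy \eqref{eq:contact}. Another trivialization
of the torsor changes $F^+$ by $ph$ with $h\in(\mu)$, and so gives the same result. Hence these data glue over $X_1$.
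\end{proof}

For example, the hypothesis on $Y_0$ holds for the flag varieties $G/B$ in good characteristic \cite{KLT99}. In the opposite direction there is a linear obstruction.

\begin{prop}\label{prop:obstruction}
Let $A=W(k)$ with $k$ a perfect field. If $X_1$ has a contact Frobenius lifting, then the obstruction in $H^1(X_0,\Fr^*\cT)$ to lifting $\Fr$ to $X_1$ maps to zero in
$H^1(X_0,\Sym^p\cT)$.
\end{prop}
\begin{proof}
Let $G$ be a phase which is homogeneous of degree $p$ in $\xi$. Then $pG$ is integral by Euler's identity, and its differential vanishes modulo $p$. As $k$ is perfect,
$pG\equiv v^p$ modulo $p$ for a linear form $v$ in $\xi$, unique modulo $p$. The class $\mathrm r(G)\in\Sym^p\cT$ of $G-v^p/p$ does not depend on the choice of $v$, and depends
only on the covector $G$. It is compatible with changes of frame, and $\mathrm r(G+h)=\mathrm r(G)+h$ for plain $h$. Thus $F\mapsto\mathrm r(S_{F,p})$ is an
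$\Fr^*\cT$-equivariant map from the torsor of Frobenius liftings to $\Sym^p\cT$. It trivializes the induced $\Sym^p\cT$-torsor.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:main}}]
For Item (1): The tangent bundle of a Grassmannian is $\mathcal S^\vee\otimes\mathcal Q$, where $\mathcal S$ and $\mathcal Q$ are the tautological bundles. The Cauchy filtration
of $\Sym^m\cT$ has as graded pieces the tensor products of a Schur functor of $\mathcal S^\vee$ with the same Schur functor of $\mathcal Q$. These are direct images of dominant
line bundles on the full flag variety. By Kempf's vanishing theorem they have no higher cohomology. So Proposition \ref{prop:exist} applies to Grassmannians.

Consider the open subscheme of $\mathrm{Gr}(2,5)$ given by $2\times5$ matrices with nonzero columns, no three of which are proportional. It is a torsor under
$\mathbb G_m^5/\mathbb G_m$ over the moduli scheme of stable $5$-tuples on $\mathbb P^1$, which is the quintic del Pezzo surface; see \cite{Sko93}. So Proposition
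\ref{prop:exist} applies to this surface too. In both cases Theorem \ref{thm:main}(1) gives a Simpson correspondence.

A Grassmannian which lifts modulo $p^2$ with its Frobenius is a projective space \cite{AWZ1}. A smooth projective rational surface with this property is toric
\cite[Prop.~6.4]{AWZ2}, and the quintic del Pezzo surface is not toric.

For Item (2): For curves and abelian varieties, $\Fr^*\cT$ is a direct summand of $\Sym^p\cT$. So in all three cases $H^1(X_0,\Fr^*\cT)\to H^1(X_0,\Sym^p\cT)$ is injective. Now
combine Theorem \ref{thm:main} with Proposition \ref{prop:obstruction}. On a curve, a Frobenius lifting $F$ gives a nonzero map $dF/p:\Fr^*\Omega^1\to\Omega^1$. For a projective
curve of genus at least two, this is impossible by comparing degrees.
\end{proof}

\begin{rmk}
For the quintic del Pezzo surface, Riemann--Roch gives $\chi(\Sym^m\cT)\sim(c_1^2-c_2)m^3/6=-m^3/3$. So $H^1(\Sym^m\cT)\neq0$ for all large $m$. Thus a Simpson correspondence can
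exist even though Frobenius does not lift and the groups containing the obstructions are nonzero.
\end{rmk}

\end{document}
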